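\documentclass[12pt,a4paper,reqno]{amsart}
\usepackage{amsmath,amsfonts,amssymb}
\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}[subsection]{Theorem}
\newtheorem{proposition}[subsection]{Proposition}
\newtheorem{lemma}[subsection]{Lemma}
\newtheorem{corollary}[subsection]{Corollary}
\newtheorem*{inductive}{Lemma \ref{ind-step}}
\theoremstyle{definition}
\newtheorem{definition}[subsection]{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}

\renewcommand{\leq}{\leqslant}
\renewcommand{\geq}{\geqslant}
\renewcommand{\Re}{\operatorname{Re}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\eps}{\varepsilon}
\newcommand{\wh}{\widehat}

\begin{document}

\title[A nearly optimal idempotent theorem]{A nearly optimal bound in the idempotent theorem}
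\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Cohen's idempotent theorem says that the Fourier--Stieltjes transform of an idempotent measure $\mu$ on a locally compact abelian group is a signed sum of finitely many indicator functions of open cosets. Green and Sanders bounded the number $L$ of terms by $\exp\exp(C\|\mu\|^4)$, and later work reduced this to $\exp(C\|\mu\|^4)$.

We prove that $L \leq \exp(\|\mu\|^{1+o(1)})$. The exponent $1$ cannot be lowered. It follows that every set $A \subseteq \Z/p\Z$ with $|A| \leq p/2$ has algebra norm at least $(\log |A|)^{1-o(1)}$, which answers the Littlewood problem modulo a prime up to the $o(1)$.
\end{abstract}

\maketitle

\section{Introduction}

Let $G$ be a locally compact abelian group. A bounded regular measure $\mu$ on $G$ is \emph{idempotent} if $\mu \ast \mu = \mu$, which happens exactly when $\wh{\mu}$ is $\{0,1\}$-valued. These measures were classified by Cohen \cite{cohen}; see also \cite[Ch.~3]{rudin}.

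\begin{theorem}[Cohen's idempotent theorem]\label{cohen-thm}
If $\mu$ is idempotent then there are $\gamma_j \in \wh{G}$ and open subgroups $\Gamma_j \leq \wh{G}$ such that
\begin{equation}\label{decomp}
\wh{\mu} = \sum_{j=1}^L \pm 1_{\gamma_j + \Gamma_j}.
\end{equation}
\end{theorem}

Green and Sanders \cite{gs} showed that if $\|\mu\| \leq M$ then one can take $L \leq \exp\exp(CM^4)$. Sanders improved this to $\exp(M^{4+o(1)})$ in \cite{sanders-bounds}, and to $\exp(M^{3+o(1)})$ for the groups $\F_2^n$ in \cite{sanders-revisited}. Carenini \cite{carenini} has recently obtained $\exp(CM^4)$, by an argument which also covers non-abelian groups. We determine the correct exponent.

\begin{theorem}[Quantitative idempotent theorem]\label{mainthm}
Let $M \geq 3$, and let $\mu$ be an idempotent measure with $\|\mu\| \leq M$. Then $\wh{\mu}$ has a representation \eqref{decomp} with
\[ L \leq \exp\big(C M^{1 + C/\log\log M}\big), \]
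in which at most $\|\mu\| + \frac{1}{100}$ different subgroups occur. Here $C$ is an absolute constant.
\end{theorem}

\begin{remark}
An interval of length $m$ in $\Z$ is the transform of a measure of norm $O(\log m)$, and it is not a signed sum of fewer than $m$ cosets. So no bound better than $\exp(cM)$ is possible, as was pointed out in \cite{gs}.
\end{remark}

It is convenient to regard $\wh{\mu}$ as a function $f$ on a discrete group, which we rename $G$, and to allow it arbitrary integer values. The norm of $\mu$ becomes the \emph{algebra norm} $\|f\|_A$. For finite $G$ this is the sum of the absolute values of the Fourier coefficients of $f$.

\begin{theorem}[Main theorem, discrete version]\label{mainthm-discrete}
Let $G$ be a discrete abelian group and let $M \geq 3$. Suppose that $f : G \to \Z$ satisfies $\|f\|_A \leq M$ and $\|f\|_\infty \leq K$. Then
\[ f = \sum_{j=1}^L \pm 1_{x_j + H_j}, \qquad L \leq \exp\big(CK M^{1 + C/\log\log M}\big), \]
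where $x_j \in G$ and the $H_j$ are subgroups, at most $\|f\|_A + \frac{1}{100}$ of them different.
\end{theorem}

Since $\|f\|_\infty \leq \|f\|_A$, this gives $L \leq \exp(M^{2+o(1)})$ for every integer-valued $f$, which also improves all of the bounds quoted above. In that generality we do not reach the exponent $1$.

A function on $\Z/p\Z$ which is a signed sum of $L$ cosets is constant outside a set of $L$ points. The following is therefore immediate.

\begin{corollary}[Littlewood's problem modulo a prime]\label{littlewood}
If $p$ is prime, $A \subseteq \Z/p\Z$ and $|A| \leq p/2$, then $\|1_A\|_A \geq (\log |A|)^{1 - o(1)}$ as $|A| \to \infty$, uniformly in $p$.
\end{corollary}

In $\Z$ the lower bound $c\log|A|$ is the theorem of Konyagin \cite{konyagin} and of McGehee, Pigno and Smith \cite{mps}. The problem modulo $p$ was taken up by Green and Konyagin \cite{gk}. For sets of density bounded away from $0$ and $1$, Sanders \cite{sanders-lg} obtained $(\log p)^{1/2 - o(1)}$, and for very small sets Konyagin and Shkredov \cite{ks} obtained $c \log |A|$. For sets of arbitrary size the bound $(\log |A|)^{1/3-o(1)}$ follows from work in \cite{sanders-bh}.

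The overall plan comes from \cite{gs}: use a Freiman-type theorem to find an approximate group which correlates with $f$, refine it until $f$ is nearly constant on its translates, pass to the subgroup it generates, and subtract. The main change is in the refinement, which uses no Bohr sets. Other borrowed ideas are credited where they appear. Theorem \ref{mainthm-discrete} occupies the body of the paper, and Theorem \ref{mainthm} is derived from it in Appendix \ref{appendix}.

\section{Notation and conventions}\label{notation}

We refer to \cite{rudin} for harmonic analysis and to \cite{tv} for additive combinatorics.

\textsc{constants.} The letter $C$ stands for a positive absolute constant which may change from one occurrence to the next. Constants with a subscript keep their values.

\textsc{the algebra norm.} Outside the appendix $G$ is discrete, and its compact dual $\wh{G}$ is written additively. Let $B(G)$ be the space of functions
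\[ \phi(x) = \int_{\wh{G}} \gamma(x) \, d\mu_\phi(\gamma), \]
where $\mu_\phi$ is a bounded regular measure, and put $\|\phi\|_A := \|\mu_\phi\|$. This norm is submultiplicative, dominates $\|\phi\|_\infty$, and does not increase on restriction to a coset. A function invariant under a subgroup $\Omega$ has the same norm on $G$ as on $G/\Omega$. All $\ell^2$-norms are taken with counting measure.

For a finitely supported probability measure $\pi$ we write $\pi^m$ for its $m$-fold convolution power, and we set $\phi \ast \pi(x) := \sum_y \pi(y)\phi(x-y)$ and $\wh{\pi}(\gamma) := \sum_y \pi(y)\overline{\gamma(y)}$. Thus $d\mu_{\phi \ast \pi} = \wh{\pi}\, d\mu_\phi$.

\textsc{cosets.} Let $\cC(G)$ be the linear span of the indicator functions of cosets. It is an algebra whose members take finitely many values, so any function of finitely many members is again a member. The level sets of an integer-valued function in $B(G)$ have indicators which are polynomials in that function. By Theorem \ref{cohen-thm}, such a function lies in $\cC(G)$.

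For $H \leq G$, let $P_H\phi$ be the function whose measure is the restriction of $\mu_\phi$ to $H^\perp$. Then $P_H\phi(x)$ is the mean value of $\phi$ on $x + H$ (with respect to any invariant mean, if $H$ is infinite). The operator $P_H$ is positive, preserves $\cC(G)$, and commutes with convolutions and with multiplication by $H$-invariant functions. Also $P_HP_{H'} = P_{H+H'}$.

\textsc{flatness.} A set $E$ with $1_E \in \cC(G)$ has \emph{density at most $\eps$ along $H$} if $P_H1_E \leq \eps$ everywhere. The same is then true along every larger subgroup. For $\eps < 1/2$, we say that $\phi \in \cC(G)$ is \emph{$\eps$-flat along $H$} if there is an $H$-invariant function $\phi^H$ such that $\{\phi \neq \phi^H\}$ has density at most $\eps$ along $H$. The function $\phi^H$ records the majority value of $\phi$ on each coset, so it is unique and lies in $\cC(G)$.

The following construction will be used twice. Fix a representation of $\phi$ as a combination of cosets, and let $H \leq G$. Intersect $H$ with all those subgroups in the representation which meet $H$ in a subgroup of finite index. The result $\Omega$ has finite index in $H$, and each subgroup in the representation either contains $\Omega$ or meets it in a subgroup of infinite index. The operator $P_\Omega$ fixes the terms of the first kind and annihilates those of the second. Hence
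\begin{equation}\label{generic}
\phi \text{ is $0$-flat along } \Omega, \quad\text{and}\quad \phi^\Omega = P_\Omega \phi .
\end{equation}

\textsc{parameters.} From now on $f : G \to \Z$ satisfies $\|f\|_A \leq M$ and $\|f\|_\infty \leq K$, where $K$ is an integer with $1 \leq K \leq M$. By increasing $M$ we may assume that it exceeds any given absolute constant, and we do so without comment. With $C_1$ the absolute constant of Lemma \ref{freiman}, put
\begin{equation}\label{params}
\begin{gathered}
R := \lceil M^{C_1 + 10} \rceil, \qquad N := R^{81}, \qquad k := 2\lfloor \tfrac14 \log_2 \log R \rfloor, \qquad n := \lceil KM R^{200/k} \rceil, \\
\delta_0 := \exp(-K \log^3 M), \qquad \delta := 4M\delta_0 .
\end{gathered}
\end{equation}
Note that $k$ is large and even, that $2^k \leq \sqrt{\log R}$, and that $n \leq R$. Note also that
\begin{equation}\label{nsize}
n \log^2 R \leq K M^{1 + C/\log\log M}.
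\end{equation}

\section{The main argument}\label{main-sec}

Here we reduce Theorem \ref{mainthm-discrete} to an inductive step, Lemma \ref{ind-step}. The induction in \cite{gs} handles functions which are only close to integer-valued, and the errors double at each stage. We shall subtract exactly integer-valued functions. They will all lie in a space of dimension $O(M)$, so that errors merely add.

Let $\cS$ be the family of all finite sums of subgroups along which $f$ is $\delta_0$-flat. It contains $\{0\}$ and is closed under addition.

\begin{lemma}[Sums of subgroups]\label{sums}
The function $f$ is $\delta$-flat along every member of $\cS$. If $V, H \in \cS$ then $\{f^V \neq f^{V+H}\}$ has density at most $2\delta$ along $H$.
\end{lemma}

\begin{proof}
Suppose first that $f$ is $\eps$-flat along $H$ and $\eps'$-flat along $H'$, where $\eps, \eps' < 1/8$. Fix a coset of $H + H'$, and let $p_a$ and $p'_a$ be the densities in it of $\{f^H = a\}$ and $\{f^{H'} = a\}$. If $\phi$ is $H$-invariant and $\phi'$ is $H'$-invariant then
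\[ P_{H+H'}(\phi\phi') = P_{H'}(\phi \, P_H\phi') = (P_{H+H'}\phi)(P_{H+H'}\phi'). \]
So $\{f^H = f^{H'}\}$ has density $\sum_a p_ap'_a$ in our coset, and this is at least $1 - \eps - \eps'$. Some $p'_a$ is therefore at least $1 - \eps - \eps'$. It follows that $f$ is $(\eps + 2\eps')$-flat along $H + H'$.

Now build a member of $\cS$ from $\{0\}$ by adding, one at a time, subgroups $H'$ along which $f$ is $\delta_0$-flat. Let $H$ be the current sum. If $f^{H+H'} = f^H$ then the flatness parameter does not increase. Otherwise it increases by at most $2\delta_0$. In this case, since $\|P_Hf - f^H\|_\infty \leq 2K\eps$ whenever $f$ is $\eps$-flat along $H$, we have
\[ |\mu_f|\big(H^\perp \setminus (H+H')^\perp\big) \geq \|P_Hf - P_{H+H'}f\|_\infty \geq 1/2. \]
This can happen at most $2M$ times, which proves the first assertion.

The set in the second assertion is $V$-invariant, so its density along $H$ is its density along $V + H$. It is contained in $\{f \neq f^V\} \cup \{f \neq f^{V+H}\}$.
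\end{proof}

Call $\phi$ \emph{short} if it is a linear combination of at most $3M$ functions $f^V$ with $V \in \cS$. The coefficients may be arbitrarily large. By Lemma \ref{sums}, a short function $\phi$ is $6M\delta$-flat along every $H \in \cS$, and $\phi^H$ is the same combination of the functions $f^{V+H}$. In particular $\phi^H$ is short, and
\begin{equation}\label{compose}
(\phi^H)^{H'} = \phi^{H+H'} \qquad (H, H' \in \cS).
\end{equation}

\begin{definition}[Admissible sequences]
Let $H_1, \dots, H_j \in \cS$, where $0 \leq j \leq 2M - 1$. For each $l$ let $f_l$ be an integer-valued, $H_l$-invariant function in the span of $f^{H_1}, \dots, f^{H_l}$. Put $u := f - f_1 - \dots - f_j$, which is short. The sequence $(H_l, f_l)_{l \leq j}$ is \emph{admissible}, with \emph{remainder} $u$, if for each $l$:
\begin{enumerate}
\item[(i)] $(f_l)^H = 0$ whenever $H \in \cS$ and $H \not\subseteq H_l$;
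\item[(ii)] $u^{H_l} = 0$;
\item[(iii)] $f_l$ is a signed sum of at most $\exp(C_2 n \log^2 R)$ indicators of cosets of $H_l$;
\item[(iv)] $|\mu_f|\big(H_l^\perp \setminus \bigcup_{i<l} H_i^\perp\big) \geq 1 - \frac{1}{200M}$.
\end{enumerate}
Here $C_2$ is a suitably large absolute constant.
\end{definition}

\begin{lemma}[Inductive step]\label{ind-step}
An admissible sequence with non-zero remainder can be extended by one term to an admissible sequence.
\end{lemma}

\begin{proof}[Proof of Theorem \ref{mainthm-discrete} assuming Lemma \ref{ind-step}]
The empty sequence is admissible. The sets in (iv) are disjoint, so the length of an admissible sequence satisfies
\[ j \leq \big(1 - \tfrac{1}{200M}\big)^{-1}\|f\|_A \leq \|f\|_A + \tfrac{1}{100}. \]
A sequence of maximal length therefore exists, and its remainder is zero. The theorem follows from (iii) and \eqref{nsize}.
\end{proof}

The main task in proving Lemma \ref{ind-step} is to find large subgroups in $\cS$. Sections \ref{calm-sec} and \ref{avg-sec} produce subgroups along which $f$ is $1/R$-flat. Section \ref{conc-sec} improves $1/R$ to $\delta_0$, using the Freiman-type lemma of Section \ref{freiman-sec}. Section \ref{round-sec} supplies what is needed for (iv).

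\section{Calm sets}\label{calm-sec}

Fix a positive measure $\nu \geq |\mu_f|$ on $\wh{G}$ of total mass $M$. Throughout this section and the next, $\gamma_1, \dots, \gamma_n$ are independent random characters with law $\nu/M$.

Let $T \subseteq G$ be finite and non-empty. Write $\rho_T$ for the law of $t - t'$, where $t$ and $t'$ are independent and uniform in $T$. For $\xi \in \wh{G}$ let $\|\xi\|_T^2$ be the variance of $\xi(t)$. Then
\[ \wh{\rho}_T(\xi) = 1 - \|\xi\|_T^2 \in [0,1] \qquad\text{and}\qquad 2\|\xi\|_T^2 = \sum_s \rho_T(s)|\xi(s) - 1|^2 . \]
The second formula shows that $\|\cdot\|_T$ is symmetric and subadditive.

\begin{definition}[Calm sets]
The set $T$ is \emph{calm} if the following hold.
\begin{enumerate}
\item[\textsc{c1}] If $\eta \in \{R^{-2}, R^{-10}\}$ and $\|\xi\|_T \geq \eta$, then with probability at least $1/2$ we have $\|\xi - \sum_i \eps_i\gamma_i\|_T > \eta^4$ for every $\eps \in \{-1,0,1\}^n$.
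\item[\textsc{c2}] For every $s \in T - T$ we have $\int_{\|\gamma\|_T < R^{-2}} |\gamma(s) - 1| \, d\nu(\gamma) \leq 6M/n$.
\end{enumerate}
\end{definition}

We find calm sets by minimising an entropy, in the spirit of the information-theoretic proof of the regularity lemma \cite{tao-reg}. Put $Q := R^{50}$ and $c_0 := 1/(500 \log Q)$. For $z$ on the unit circle let $[z]$ be a nearest $Q$th root of unity, with ties broken by a fixed rule, and let
\[ Y(t) := ([\gamma_1(t)], \dots, [\gamma_n(t)]). \]
For a finite non-empty set $X$, let $h(X)$ be the Shannon entropy of $Y(t)$ for $t$ uniform in $X$, computed for fixed $\gamma_1, \dots, \gamma_n$ and then averaged over them. Thus $0 \leq h(X) \leq n \log Q$.

For non-empty $E \subseteq X$ put $p_E := |E|/|X|$. Let $d(E)$ be the Kullback--Leibler divergence of the law of $Y$ on $E$ from its law on $X$, averaged in the same way. For every partition $\cP$ of $X$ we have
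\begin{equation}\label{chain}
h(X) - \sum_{E \in \cP} p_E h(E) = \sum_{E \in \cP} p_E \, d(E) \geq 0 .
\end{equation}

\begin{definition}[Stable sets]
The \emph{cost} of a partition $\cP$ of $X$ is
\[ h(\cP) := \sum_{E \in \cP} p_E\big(h(E) + c_0 \log(1/p_E)\big). \]
The set $X$ is \emph{stable} if $h(\cP) \geq h(X)$ for all $\cP$.
\end{definition}

Replacing a part $E$ by a partition $\cP'$ of $E$ changes the cost by $p_E(h(\cP') - h(E))$. By \eqref{chain}, this change is at most $c_0 p_E \log |\cP'|$. The same formula shows that a partition of $X$ of least cost has stable parts. Its cost is at most $h(X)$.

\begin{lemma}[Finding calm sets]\label{find-calm}
Every stable set $X$ has a calm subset $T$ with $|T| \geq |X|/4$.
\end{lemma}

\begin{proof}
Take a maximal disjoint family of sets $E \subseteq X$ with $p_E \geq 1/Q$ and $d(E) > 1/200$, and let $X'$ be the part of $X$ which they do not cover. Together with $X'$ they partition $X$ into at most $Q + 1$ parts. If $|X'| \leq |X|/2$ then, by \eqref{chain}, this partition costs at most $h(X) - \frac{1}{400} + c_0\log(Q+1) < h(X)$. So $|X'| > |X|/2$.

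Call $E \subseteq X'$ \emph{large} if $p_E \geq 1/Q$. Large sets have $d(E) \leq 1/200$. By Pinsker's inequality and concavity, the laws of $Y$ on a large set and on $X$ are at average total variation distance at most $1/20$. Hence, if $E$ and $E'$ are large and $\mathcal{E}$ is an event determined by $\gamma_1, \dots, \gamma_n$ and $Y(t)$, then
\begin{equation}\label{indist}
|\Prob_{E}(\mathcal{E}) - \Prob_{E'}(\mathcal{E})| \leq 1/10 .
\end{equation}
The subscript indicates the set from which $t$ is drawn, independently of the $\gamma_i$.

We first arrange \textsc{c2}. Put $\Gamma := \{\gamma : \|\gamma\|_{X'} \leq 2R^{-2}\}$ and $m(\gamma) := \E_{t \in X'}\gamma(t)$. Call $t \in X'$ an \emph{outlier} if
\[ \nu\{\gamma \in \Gamma : |\gamma(t) - m(\gamma)| > 1/n\} > M/n . \]
Let $\mathcal{E}$ be the event that some $\gamma_i$ lies in $\Gamma$ and has $|[\gamma_i(t)] - m(\gamma_i)| > 1/(2n)$. For an outlier $t$ it has probability at least $1 - (1-1/n)^n > 1/2$. On the other hand Chebyshev's inequality gives $\Prob_{X'}(\mathcal{E}) \leq n(3n)^2(2R^{-2})^2 \leq 36/R$. By \eqref{indist}, the set of outliers is not large.

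Let $T$ be $X'$ with the outliers removed. Then $|T| \geq |X|/4$ and $\|\gamma\|_{X'}^2 \leq \|\gamma\|_T^2 + 8/Q$, so $\Gamma$ contains every $\gamma$ with $\|\gamma\|_T < R^{-2}$. Each $t \in T$ satisfies $\int_\Gamma |\gamma(t) - m(\gamma)| \, d\nu \leq 3M/n$. This gives \textsc{c2}.

For \textsc{c1}, suppose that $\|\xi\|_T \geq \eta$. Since $\E_{t,t' \in T}|\xi(t) - \xi(t')|^2 \geq 2\eta^2$, a proportion at least $\eta^2/4$ of pairs have $|\xi(t) - \xi(t')| \geq \eta$. Divide the circle into at most $51/\eta$ arcs of length at most $\eta/8$. By the pigeonhole principle there are two arcs $I, I'$, at distance at least $3\eta/4$, such that the sets
\[ E := \{t \in T : \xi(t) \in I\}, \qquad E' := \{t \in T : \xi(t) \in I'\} \]
both have size at least $2^{-14}\eta^4|T|$. In particular they are large.

Let $p$ be the probability that $\xi = \sum_i \eps_i\gamma_i + \zeta$ for some $\eps \in \{-1,0,1\}^n$ and some $\zeta$ with $\|\zeta\|_T \leq \eta^4$. When this happens, take the first such $\eps$ in a fixed order and put
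\[ z := \big(\E_{t' \in T}\zeta(t')\big) \prod_i [\gamma_i(t)]^{\eps_i}. \]
Then $|\xi(t) - z| \leq |\zeta(t) - \E_T\zeta| + \eta/8$. By Chebyshev's inequality, this is at most $\eta/4$ for all but a proportion $2^{20}\eta^2 \leq 1/100$ of the $t \in E$, and likewise for $E'$. So the event that $z$ is defined and lies within $\eta/4$ of $I$ has probability at least $0.99p$ on $E$ and at most $0.01p$ on $E'$. Now \eqref{indist} gives $p \leq 1/2$.
\end{proof}

\section{Averaging over a calm set}\label{avg-sec}

This section shows that $f$ is nearly constant under a long random walk with steps in $T - T$, wherever the walk starts.

\begin{proposition}\label{walk}
Let $T$ be calm, and let $H$ be the subgroup generated by $T - T$. There is an $H$-invariant, integer-valued $g_T \in \cC(G)$ with $\|g_T\|_\infty \leq K$ such that
\[ 1_{\{f \neq g_T\}} \ast \rho_T^m \leq 1/R \qquad \text{for all } m \geq N. \]
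\end{proposition}

Fix a calm set $T$ and an element $s \in T - T$, and put
\[ u(x) := f(x+s) - f(x), \qquad \pi_1 := \rho_T^{R^{18}}, \qquad \pi_2 := \rho_T^N . \]
Then $\|u\|_\infty \leq 2K$ and $d\mu_u(\gamma) = (\gamma(s) - 1)\,d\mu_f(\gamma)$, so $|\mu_u| \leq 2\nu$. The measures $\pi_1$ and $\pi_2$ are symmetric, with transforms in $[0,1]$. We shall show that $u$ is mostly zero, first weakly and then strongly.

The weak estimate comes from extracting the linear term of a Riesz product at a logarithmic cost. This device is classical (see M\'ela \cite{mela}), and a version of it was applied to the Littlewood problem in \cite{sanders-lg}.

\begin{lemma}[Weak sparsity]\label{weak}
We have $1_{\{u \neq 0\}} \ast \pi_1 \leq R^{-100/k}$.
\end{lemma}

\begin{proof}
Translating $f$ does not change $|\mu_f|$, so it is enough to work at $0$. Let $y$ have law $\pi_1$ and put $c(\gamma) := \E_y u(y)\gamma(y)$. By \textsc{c2},
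\begin{equation}\label{split}
\E_y u(y)^2 = \int c \, d\mu_u \leq \frac{12KM}{n} + 2\int_{\|\gamma\|_T \geq R^{-2}} |c(\gamma)| \, d\nu(\gamma).
\end{equation}
Call an index $i$ \emph{free} if $\|\gamma_i - \sum_{j \neq i}\eps_j\gamma_j\|_T > R^{-8}$ for all $\eps_j \in \{-1,0,1\}$, and let $\Lambda$ be the set of free indices. Conditionally on any value of $\gamma_i$ with $\|\gamma_i\|_T \geq R^{-2}$, the index $i$ is free with probability at least $1/2$, by \textsc{c1}. Hence
\begin{equation}\label{free}
\int_{\|\gamma\|_T \geq R^{-2}} |c| \, d\nu \leq \frac{2M}{n} \, \E \sum_{i \in \Lambda} |c(\gamma_i)| .
\end{equation}

Now fix $\gamma_1, \dots, \gamma_n$. Every non-trivial $\{-1,0,1\}$-combination $\xi$ of the $\gamma_i$ with $i \in \Lambda$ has $\wh{\pi}_1(\xi) \leq (1 - R^{-16})^{R^{18}} \leq \exp(-R^2)$. As $n \leq R$, expanding the product gives
\begin{equation}\label{riesz}
\E_y \prod_{i \in \Lambda}\big(1 + \Re(z_i\gamma_i(y))\big) \leq 2 \qquad \text{whenever all } |z_i| \leq 1 .
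\end{equation}
Choose unimodular $\omega_i$ with $\omega_ic(\gamma_i) = |c(\gamma_i)|$, and consider the real polynomial
\[ q(\tau) = \sum_j q_j\tau^j := \E_y \, u(y) \prod_{i \in \Lambda}\big(1 + \tau\Re(\omega_i\gamma_i(y))\big). \]
Then $q_1 = \sum_{i \in \Lambda}|c(\gamma_i)|$. By \eqref{riesz} we have $|q| \leq 4K$ on $[-1,1]$. Since $\wh{\pi}_1 \geq 0$, we also have
\begin{align*}
\sum_j |q_j| &\leq \int \sum_{\eps \in \{-1,0,1\}^\Lambda} 2^{-\sum_i|\eps_i|} \, \wh{\pi}_1\Big(\gamma + \sum_i \eps_i\gamma_i\Big) \, d|\mu_u|(\gamma) \\
&= \int \E_y \, \gamma(y)\prod_{i \in \Lambda}(1 + \Re\gamma_i(y)) \, d|\mu_u|(\gamma) \leq 4M .
\end{align*}
So the truncation of $q$ at degree $d := \lceil \log_2 (4M) \rceil$ is bounded by $4K + 1$ on $[-\frac12, \frac12]$. Bernstein's inequality for polynomials gives $q_1 \leq 2d(4K+1)$.

Inserting this into \eqref{free} and \eqref{split}, we find that $\E_y u(y)^2 \leq CKM(\log M)/n \leq R^{-100/k}$. The lemma follows because $u$ is integer-valued.
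\end{proof}

For $\xi_1, \dots, \xi_k \in \wh{G}$ and $I \subseteq [k]$ write $\xi_I := \sum_{i \in I}\xi_i$. Call $I$ \emph{proper} if it is neither empty nor all of $[k]$. Let $\cZ$ be the set of $k$-tuples with
\[ \|\xi_{[k]}\|_T \leq R^{-40} \qquad\text{and}\qquad \|\xi_I\|_T \geq R^{-10} \text{ for all proper } I. \]
These are approximate minimal linear relations. To show that they are rare we pass to a well-spread link, as in proofs of the sunflower lemma (see \cite{alwz}).

\begin{lemma}[Minimal relations]\label{circuits}
We have $\nu^{\otimes k}(\cZ) \leq M(10k^2M/n)^{k-1}$.
\end{lemma}

\begin{proof}
The set $\cZ$ is invariant under permuting coordinates, and we may assume that it is non-empty. For $1 \leq j \leq k$ and $b \in \wh{G}^j$, let $w(b)$ be the probability that $k - j$ independent samples from $\nu/M$ complete $b$ to a member of $\cZ$. Put $w_j := \sup_b w(b)$, so that $w_k = 1$, and put $\lambda := n/(10k^2)$. It suffices to prove that $w_1\lambda^{k-1} \leq 1$.

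Suppose not, and choose $j$ to maximise $w_j\lambda^{k-j}$. Then $m := k - j \geq 1$, and $w_{j+i} \leq \lambda^iw_j$ for $0 \leq i \leq m$. Pick $b \in \wh{G}^j$ with $w(b) \geq w_j/2 > 0$. Let $Z$ count the $m$-element sets $S \subseteq [n]$ for which $(\gamma_i)_{i \in S}$ completes $b$ to a member of $\cZ$. Then
\[ \E Z = \binom{n}{m}w(b) \geq \frac{n^mw_j}{4 \, m!}. \]
Sorting pairs of sets by the size $i$ of their intersection, we get
\[ \frac{\E Z^2}{\E Z} \leq \E Z + \sum_{i=1}^m \binom{m}{i}\frac{n^{m-i}}{(m-i)!}w_{j+i} \leq \E Z\Big(1 + 4\sum_{i=1}^m\binom{m}{i}(10k)^{-i}\Big) \leq \frac32\,\E Z . \]
By the Cauchy--Schwarz inequality, $\Prob(Z > 0) \geq 2/3$.

The sum $\xi$ of the entries of $b$ has $\|\xi\|_T \geq R^{-10}$. When $Z > 0$ there is a set $S$ with $\|\xi + \sum_{i \in S}\gamma_i\|_T \leq R^{-40}$. This contradicts \textsc{c1}.
\end{proof}

\begin{lemma}[Strong sparsity]\label{strong}
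We have $u^k \ast \pi_2 \leq 2R^{-100}$.
\end{lemma}

\begin{proof}
The Fourier expansion of $u^k \ast \pi_2$ runs over approximate relations. We filter out those which are not minimal, by setting
\[ W(x) := \int \xi_{[k]}(x)\,\wh{\pi}_2(\xi_{[k]}) \prod_{I \text{ proper}}\big(1 - \wh{\pi}_1(\xi_I)\wh{\pi}_1(\xi_{[k] \setminus I})\big)^k \, d\mu_u(\xi_1) \cdots d\mu_u(\xi_k). \]
The integrand has modulus at most $1$. If $\|\xi_{[k]}\|_T > R^{-40}$ then $\wh{\pi}_2(\xi_{[k]}) \leq \exp(-R)$. If $\|\xi_{[k]}\|_T \leq R^{-40}$ and $\|\xi_I\|_T < R^{-10}$ for some proper $I$, then $\|\xi_{[k] \setminus I}\|_T \leq 2R^{-10}$, and the factor indexed by $I$ is at most $(5R^{18}R^{-20})^k \leq R^{-k}$. All remaining tuples lie in $\cZ$. By Lemma \ref{circuits} and \eqref{params},
\begin{equation}\label{Wsmall}
\|W\|_\infty \leq (2M)^k\big(\exp(-R) + R^{-k}\big) + 2^kM(10k^2R^{-200/k})^{k-1} \leq R^{-100}.
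\end{equation}

Now multiply out the product in $W$. There are at most $2^{k2^k}$ terms, and the term in which $1$ is chosen from every factor is $u^k \ast \pi_2(x)$. Each other term has the form
\[ \pm \E \prod_{i=1}^k u(x + y + y_i). \]
Here $y$ has law $\pi_2$, and each $y_i$ is a sum of some members of a family of variables with law $\pi_1$, independent of one another and of $y$. Moreover there is a proper $I$ such that one member of the family occurs in $y_i$ precisely when $i \in I$, and another precisely when $i \notin I$.

For each $i$ choose an index $i'$ such that exactly one of $i, i'$ is in $I$. Since $k$ is even,
\[ \Big|\prod_{i=1}^k u(x + y + y_i)\Big| \leq \sum_{i=1}^k u(x + y + y_i)^k \, 1_{\{u \neq 0\}}(x + y + y_{i'}). \]
Put $\alpha := \|u^k \ast \pi_2\|_\infty$. In the $i$th summand, average first over a variable which occurs in $y_{i'}$ but not in $y_i$, using Lemma \ref{weak}, and then over $y$. This shows that the summand has mean at most $R^{-100/k}\alpha$. Therefore
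\[ \alpha \leq \|W\|_\infty + k2^{k2^k}R^{-100/k}\alpha . \]
Since $2^k \leq \sqrt{\log R}$, the coefficient of $\alpha$ on the right is at most $1/2$. The result follows from \eqref{Wsmall}.
\end{proof}

\begin{proof}[Proof of Proposition \ref{walk}]
Let $y$ have law $\pi_2$. As $|u| \leq u^k$, Lemma \ref{strong} shows that
\begin{equation}\label{onestep}
\E_y|f(x + y + s) - f(x + y)| \leq 2R^{-100} \qquad (x \in G, \ s \in T - T).
\end{equation}
Put $N' := R^{87}$ and $F := f \ast \rho_T^{N'}$. Applying \eqref{onestep} to each of the $N'$ steps of the walk gives $\E_y|f(x+y) - F(x+y)| \leq 2R^{-13}$. Also $\E_y|\gamma(y) - 1|^2 \leq 2N\|\gamma\|_T^2$, and so
\[ \E_y|F(x+y) - F(x)| \leq M \sup_{0 \leq v \leq 1}(1-v)^{N'}\sqrt{2Nv} \leq M\sqrt{N/N'} = MR^{-3}. \]
Hence $\E_y|f(x+y) - F(x)| \leq R^{-2}$ for every $x$.

Let $g_T(x)$ be the integer nearest to $F(x)$. Then $|F - g_T| \leq R^{-2}$, and $f(x+y) \neq g_T(x)$ with probability at most $2R^{-2}$. Since $N' \geq N$, \eqref{onestep} gives $|F(x+s) - F(x)| \leq 2R^{-100}$ for $s \in T - T$. So $g_T$ is $H$-invariant. As $y \in H$, this proves the proposition for $m = N$, and larger $m$ follow by convolving further.
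\end{proof}

\section{A Freiman-type lemma}\label{freiman-sec}

We use the following form of the Bogolyubov--Ruzsa lemma, which is contained in \cite[Theorem 1.1]{sanders-br}.

\begin{theorem}[Sanders]\label{br}
Let $A$ be a finite non-empty subset of an abelian group with $|A + A| \leq \sigma|A|$, where $\sigma \geq 2$. Then $2A - 2A$ contains a set
\[ B' = V + \{n_1x_1 + \dots + n_dx_d : n_i \in \Z, \ |n_i| \leq L_i\}, \]
where $V$ is a subgroup, $d \leq C\log^6\sigma$ and $|B'| \geq \exp(-C\log^7\sigma)|A|$.
\end{theorem}

A set with small algebra norm has large additive energy, by H\"older's inequality; this is the starting point of \cite{sanders-bh}, for example. We need to know that an approximation in $\ell^2$ is enough.

\begin{lemma}\label{freiman}
There is an absolute constant $C_1$ such that the following holds for all large $M$. Let $u$ and $v$ be finitely supported functions on an abelian group, with $u$ integer-valued and non-zero. Suppose that $\|v\|_A \leq 2M$ and $\|u - v\|_2^2 \leq \frac18\|u\|_2^2$. Then for each integer $1 \leq m \leq \exp(\log^{3/2} M)$ there is a finite set $B$ with
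\[ |B| \geq \exp(-\log^8 M)\|u\|_2^2 \]
such that every probability measure $\pi$ on $mB - mB$ has $\|1_{\{u \neq 0\}} \ast \pi\|_\infty \geq M^{-C_1}$.
\end{lemma}

\begin{proof}
Let $A$ be the set on which $u \neq 0$ and $|u - v| \leq |u|/2$. Off $A$ we have $|u| \leq 2|u - v|$, so $A$ carries at least half of $\|u\|_2^2$. On $A$ we have $|u| \leq 2|v| \leq 4M$. Hence $\|u\|_2^2 \leq 32M^2|A|$.

Put $\phi := 1_A\operatorname{sgn}u$. By Plancherel's theorem and H\"older's inequality, with Haar probability measure on the dual group,
\[ |A|/2 \leq |\langle v, \phi\rangle| \leq \|\wh{v}\|_{4/3}\|\wh{\phi}\|_4 \leq (\|v\|_A\|v\|_2)^{1/2}\|\wh{\phi}\|_4 . \]
As $\|v\|_2 \leq 2\|u\|_2$, the number of additive quadruples in $A$ is at least $\|\wh{\phi}\|_4^4 \geq 2^{-13}M^{-4}|A|^3$. The Balog--Szemer\'edi--Gowers theorem \cite[Ch.~2]{tv} now gives $A' \subseteq A$ with $|A'| \geq M^{-C}|A|$ and $|A' + A'| \leq M^C|A'|$.

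Let $B' \subseteq 2A' - 2A'$ be given by Theorem \ref{br}, and define $B$ by replacing each $L_i$ with $L_i/(2m)$. Then $mB - mB \subseteq B'$, and $B'$ is covered by $(6m)^d$ translates of $B$. This gives the lower bound on $|B|$.

If $\pi$ is supported on $B'$ then $1_{A'} \ast \pi$ has sum $|A'|$ and is supported on $3A' - 2A'$. By the Pl\"unnecke--Ruzsa inequality, this set has size at most $M^{C_1}|A'|$ for an absolute constant $C_1$.
\end{proof}

\section{Concentration on a subgroup}\label{conc-sec}

\begin{proposition}\label{conc}
Every finite non-empty set $T_0 \subseteq G$ has a subset $T$ with
\[ |T| \geq \exp(-Cn\log^2 R)|T_0| \]
such that $f$ is $\delta_0$-flat along the subgroup $H$ generated by $T - T$, and
\[ 1_{\{f \neq f^H\}} \ast \rho_T^N \leq 1/R . \]
\end{proposition}

\begin{proof}
Put $D := K\log^9 M$ and $\kappa := 1/(R^2N)$. For non-empty $X \subseteq T_0$ define
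\[ \Phi(X) := \int \log(\|\gamma\|_X^2 + \kappa) \, d\nu(\gamma), \qquad \Psi(X) := h(X) + D\Phi(X) + c_0\log\frac{|T_0|}{|X|}. \]
Let $X$ minimise $\Psi$. Comparison with $T_0$ shows that
\[ c_0\log(|T_0|/|X|) \leq n\log Q + DM\log(1 + 1/\kappa) \leq Cn\log R. \]

For $E \subseteq X$ put $r_E(\gamma) := (\|\gamma\|_E^2 + \kappa)/(\|\gamma\|_X^2 + \kappa)$. If $\cP$ is a partition of $X$ then $\sum_E p_Er_E \leq 1$, by the law of total variance. The function $r - 1 - \log r$ is non-negative, and it is at least $1$ for $r \leq 1/10$. Therefore
\[ \Phi(X) - \sum_E p_E\Phi(E) \geq \sum_E p_E\int(r_E - 1 - \log r_E)\,d\nu \geq \sum_E p_E \, \nu\{r_E \leq \tfrac{1}{10}\}. \]
Since $\sum_E p_E\Psi(E) \geq \Psi(X)$, we deduce that
\begin{equation}\label{extremal}
h(\cP) - h(X) \geq D\sum_{E \in \cP} p_E \, \nu\{r_E \leq \tfrac{1}{10}\}.
\end{equation}
In particular $X$ is stable. Let $T \subseteq X$ be the calm set provided by Lemma \ref{find-calm}, and let $H$ be generated by $T - T$. The set $T$ has the required size. By Proposition \ref{walk}, it remains to show that $\{f \neq g_T\}$ has density at most $\delta_0$ along $H$.

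We first claim that
\begin{equation}\label{claim}
\text{if } E \subseteq T \text{ is calm and } g_E \neq g_T, \text{ then } \nu\{r_E \leq \tfrac{1}{10}\} \geq \tfrac12 .
\end{equation}
Put $m := R^3N$. By Proposition \ref{walk}, $f \ast \rho_E^m$ is uniformly within $2K/R$ of $g_E$. Since $\rho_E$ is supported on $H$, the function $f \ast \rho_T^N \ast \rho_E^m$ is uniformly within $2K/R$ of $g_T$. Hence
\[ \int \wh{\rho}_E(\gamma)^m\big(1 - \wh{\rho}_T(\gamma)^N\big) \, d\nu(\gamma) \geq 1 - 4K/R . \]
The integrand is at most $1$, and it is at most $1/R$ unless both $\|\gamma\|_E^2 \leq \kappa$ and $\|\gamma\|_T^2 \geq R\kappa$. So these two inequalities hold on a set of $\nu$-measure at least $1/2$. As $\|\gamma\|_X^2 \geq \|\gamma\|_T^2/4$, we have $r_E \leq 8/R$ on that set. This proves \eqref{claim}.

Now suppose that $\{f \neq g_T\}$ has density greater than $\delta_0$ in some coset $x_0 + H$. By \eqref{generic} there is a subgroup $\Omega$ of finite index in $H$ along which $f$ is $0$-flat. Then
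\begin{equation}\label{exceptional}
P_\Omega 1_{\{f \neq g_T\}} = 1_{\{f^\Omega \neq g_T\}}.
\end{equation}
The function $u(y) := (f^\Omega - g_T)(x_0 + y)$ on the finite group $H/\Omega$ is integer-valued, with $\|u\|_A \leq M + K \leq 2M$ and $\|u\|_2^2 \geq \delta_0|H/\Omega|$. Apply Lemma \ref{freiman} with $v = u$ and $m = 2N$, obtaining $B \subseteq H/\Omega$.

By Ruzsa's covering lemma, $H/\Omega$ is covered by at most $|H/\Omega|/|B| \leq \exp(D)$ translates of $B - B$. Since $T$ lies in a coset of $H$, we may partition it into at most $\exp(D)$ cells, each with difference set contained in $2B - 2B$ modulo $\Omega$. If $E$ is a calm subset of a cell, then $\rho_E^N$ is supported on $2NB - 2NB$ modulo $\Omega$. By \eqref{exceptional} and the choice of $B$,
\[ \|1_{\{f \neq g_T\}} \ast \rho_E^N\|_\infty \geq \|1_{\{f^\Omega \neq g_T\}} \ast \rho_E^N\|_\infty \geq M^{-C_1} > 1/R . \]
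Thus $g_E \neq g_T$, and \eqref{claim} applies to $E$.

Finally, partition $X$ in three stages. First divide it into $X \setminus T$ and the cells; this costs at most $h(X) + c_0(D+1)$. Next replace each cell by a partition of least cost, which does not increase the total. The new pieces are stable, so by Lemma \ref{find-calm} we may split from each a calm subset containing at least a quarter of it. This adds at most $c_0$ to the cost. In the resulting partition, calm subsets of cells make up at least $1/16$ of $X$. So \eqref{extremal} and \eqref{claim} give $c_0(D+2) \geq D/32$, which is false.
\end{proof}

\section{Rounding}\label{round-sec}

If $f$ is $\delta$-flat along $H$ then $f^H$ is within $2K\delta$ of $P_Hf$. We need an error exponentially small in $M$, and we can have one after making a correction of small algebra norm. The proof adapts the usual Newton iteration for lifting approximate idempotents, with a truncation at each stage to keep the norm bounded.

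\begin{proposition}\label{round}
If $f$ is $\delta$-flat along $H$, then $f^H = P_Hf + a + b$ with $a, b \in B(G)$, $\|a\|_A \leq M^{-2}$ and $\|b\|_\infty \leq \exp(-4M)$.
\end{proposition}

\begin{proof}
For $\phi \in B(G)$ and a coset $\chi = \gamma + H^\perp$, let $\phi_\chi := \gamma P_H(\overline{\gamma}\phi)$. Its measure is the restriction of $\mu_\phi$ to $\chi$. We write $0$ for the coset $H^\perp$, so that $\phi_0 = P_H\phi$. Put $\|\phi\|_* := \sup_\chi\|\phi_\chi\|_A$. Since multiplying functions convolves their measures, $\|\phi\psi\|_* \leq \|\phi\|_*\|\psi\|_A$.

Let $u := f - f^H$, which takes integer values in $[-2K, 2K]$. Then $u - u_0 = f - f_0$, and $\|u_\chi\|_\infty \leq \|P_H|u|\|_\infty \leq 2K\delta$ for every $\chi$.

Put $q(z) := \prod_{|j| \leq 2K}(z - j)$ and
\[ p(z) := z - \sum_{|j| \leq 2K}\frac{q(z)^2}{(z-j)q'(j)^2}. \]
This polynomial satisfies $p(j) = j$ and $p'(j) = 0$ for integers $|j| \leq 2K$; in particular it has no constant term. Its degree is at most $8K + 1$, and its coefficients are at most $M^{CK}$ in absolute value. So there is $\Lambda = M^{CK}$ such that
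\begin{equation}\label{newton}
\|p(\phi)\|_* \leq \Lambda\|\phi\|_* \quad\text{and}\quad \|p(\phi) - u\|_\infty \leq \Lambda\|\phi - u\|_\infty^2
\end{equation}
whenever $\|\phi\|_A \leq M + 1$ and $\|\phi - u\|_\infty \leq 1$.

Let $J := \lceil\log_2(4M)\rceil$. For $0 \leq i \leq J$ put
\[ \eta_i := M^{-2}\Lambda^{i-J}, \qquad S_i := \{0\} \cup \{\chi : \|f_\chi\|_A > \eta_i\}. \]
With $\Theta := 2M\Lambda/\eta_0$ we have $\Lambda|S_i| \leq \Theta \leq \exp(CK\log^2 M)$. We construct functions $v^{(i)}$ satisfying
\begin{equation}\label{iterate}
\|v^{(i)}\|_A \leq M + 1, \qquad \|v^{(i)}\|_* \leq \eta_i, \qquad \|v^{(i)} - u\|_\infty \leq \Theta^{-1}\exp(-2^i).
\end{equation}
Begin with
\[ v^{(0)} := u - \sum_{\chi \in S_0}u_\chi = f - \sum_{\chi \in S_0}f_\chi . \]
The first two bounds are clear. The third holds because $2K\delta\Theta^2 \leq \exp(-1)$, by \eqref{params}.

Given $v^{(i)}$, put $w := p(v^{(i)})$ and
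\[ v^{(i+1)} := u + \sum_{\chi \in S_{i+1}}(w - u)_\chi = f + \sum_{\chi \in S_{i+1}}(w_\chi - f_\chi). \]
By \eqref{newton}, every $w_\chi$ has algebra norm at most $\eta_{i+1}$. For $\chi \neq 0$ in $S_{i+1}$ this is less than the norm of the piece $f_\chi$ which it replaces. The first two bounds in \eqref{iterate} follow. For the third,
\[ \|v^{(i+1)} - u\|_\infty \leq |S_{i+1}|\,\Lambda\,\Theta^{-2}\exp(-2^{i+1}) \leq \Theta^{-1}\exp(-2^{i+1}). \]

Since $f^H = P_Hf - P_Hu$, we may take $a := -P_Hv^{(J)}$ and $b := P_H(v^{(J)} - u)$.
\end{proof}

\section{The inductive step}

We can now prove the lemma from Section \ref{main-sec}, which we restate.

\begin{inductive}[Inductive step]
An admissible sequence with non-zero remainder can be extended by one term to an admissible sequence.
\end{inductive}

\begin{proof}
Let the sequence be $(H_l, f_l)_{l \leq j}$, with remainder $u \neq 0$. By (iv) we have $j \leq M + 1$, so there is room for another term. Put
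\[ \Pi := \prod_{l \leq j}(1 - P_{H_l}). \]
This operator restricts measures to the complement of $\bigcup_l H_l^\perp$. It annihilates each $f_l$, so $\Pi u = \Pi f$.

\emph{Passing to finite support.} As in the appendix of \cite{gs}, we sort subgroups by commensurability. Write $V \preceq V'$ if $V \cap V'$ has finite index in $V$. Represent $u$ as a combination of cosets, using as few commensurability classes of subgroups as possible, and let $V_1$ be a $\preceq$-maximal subgroup in this representation. Apply the construction leading to \eqref{generic} to $V_1$, using the subgroups which occur here together with those in a representation of $f$. We obtain $\Omega$ of finite index in $V_1$ along which both $u$ and $f$ are $0$-flat. In particular $\Omega \in \cS$.

By maximality, $u^\Omega = P_\Omega u$ is the sum of the terms whose subgroups are commensurable with $V_1$. So it is finitely supported on $G/\Omega$. It is non-zero, since otherwise that class could be deleted. Below, all $\ell^2$-norms are taken on $G/\Omega$.

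Suppose that $\phi$ is short, $\Omega$-invariant and finitely supported on $G/\Omega$, and that $\phi^{H_l} = 0$ for all $l \leq j$. Then its support has density at most $6M\delta$ along each $H_l$, and the Cauchy--Schwarz inequality gives $\|P_{H_l}\phi\|_2^2 \leq 6M\delta\|\phi\|_2^2$. The $P_{H_l}$ are commuting orthogonal projections on $\ell^2(G/\Omega)$ which preserve finiteness of support. Hence
\begin{equation}\label{leak}
\|\phi - \Pi\phi\|_2^2 \leq \sum_{l \leq j}\|P_{H_l}\phi\|_2^2 \leq 12M^2\delta\|\phi\|_2^2 .
\end{equation}

\emph{Finding a subgroup.} By (ii) and \eqref{compose}, the estimate \eqref{leak} applies to $\phi = u^\Omega$. Moreover $\Pi u^\Omega = P_\Omega\Pi f$ has algebra norm at most $M$. So Lemma \ref{freiman}, with $m = N$, gives a set $B \subseteq G/\Omega$ with $|B| \geq \exp(-\log^8 M)\|u^\Omega\|_2^2$.

The function $f^\Omega$ on $G/\Omega$ satisfies the same hypotheses as $f$. Apply Proposition \ref{conc} to it with $T_0 = B$. We obtain a set $T \subseteq B$, and we let $H/\Omega$ be the subgroup generated by $T - T$. Since $f$ is $0$-flat along $\Omega$, it is $\delta_0$-flat along $H$, and so $H \in \cS$. Writing $\pi := \rho_T^N$, we have
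\begin{equation}\label{Hprops}
|H/\Omega| \geq |T| \geq \exp(-Cn\log^2 R)\|u^\Omega\|_2^2, \qquad 1_{\{f^\Omega \neq f^H\}} \ast \pi \leq 1/R .
\end{equation}

We claim that $u^H \neq 0$. The function $u^\Omega$ is a combination of at most $2M$ functions $f^V$ with $\Omega \subseteq V \in \cS$, and $u^H$ is the same combination of the $f^{V+H}$. For each such $V$,
\[ 1_{\{f^V \neq f^{V+H}\}} \leq 1_{\{f^\Omega \neq f^V\}} + 1_{\{f^\Omega \neq f^H\}} + 1_{\{f^H \neq f^{V+H}\}}. \]
Apply $P_V$, which fixes the left-hand side, and then convolve with $\pi$. The outer terms on the right contribute at most $2\delta$ each by Lemma \ref{sums}, and the middle term at most $1/R$ by \eqref{Hprops}. Summing over $V$,
\[ 1_{\{u^\Omega \neq u^H\}} \ast \pi \leq 2M(4\delta + 1/R) < M^{-C_1}. \]
Since $\pi$ is supported on $NB - NB$, the choice of $B$ rules out $u^H = 0$.

\emph{The new term.} If $\Omega \subseteq H' \in \cS$ and $u^{H'} \neq 0$, then by \eqref{compose} the finitely supported function $u^\Omega$ is non-zero on more than half of a coset of $H'/\Omega$. So the orders of such groups $H'/\Omega$ are finite and bounded. We may therefore choose $H' \in \cS$ maximal subject to $H' \supseteq H$ and $u^{H'} \neq 0$. Put
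\[ H_{j+1} := H', \qquad f_{j+1} := u^{H'}. \]
This function is integer-valued and $H'$-invariant. By (i) for the earlier terms,
\begin{equation}\label{newterm}
f_{j+1} = f^{H'} - \sum_{l \leq j \,:\, H' \subseteq H_l} f_l ,
\end{equation}
so it lies in the required span. It remains to check (i)--(iv).

If $V \in \cS$ and $V \not\subseteq H'$, then $(f_{j+1})^V = u^{H'+V} = 0$ by maximality. This is (i).

For $l \leq j$ we have $(f_{j+1})^{H_l} = (u^{H_l})^{H'} = 0$. Also $(u - f_{j+1})^{H'} = 0$. This gives (ii) for the new remainder.

On each coset $W$ of $H'/\Omega$, the function $u^\Omega$ takes the value $f_{j+1}(W)$ more than half of the time. Since $u^\Omega$ is integer-valued,
\[ |H'/\Omega|\sum_W|f_{j+1}(W)| \leq 2\sum_{x \in G/\Omega}|u^\Omega(x)| \leq 2\|u^\Omega\|_2^2 . \]
Together with \eqref{Hprops}, this gives (iii).

Finally, \eqref{leak} applies to $\phi = f_{j+1}$. So at some point of the support of $f_{j+1}$ we have $|f_{j+1} - \Pi f_{j+1}| \leq M^{-2}|f_{j+1}|$, and therefore $\|\Pi f_{j+1}\|_\infty \geq 1 - M^{-2}$. By \eqref{newterm} and Proposition \ref{round},
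\[ \Pi f_{j+1} = \Pi f^{H'} = \Pi P_{H'}f + \Pi a + \Pi b. \]
Here $\|\Pi a\|_\infty \leq \|a\|_A \leq M^{-2}$ and $\|\Pi b\|_\infty \leq 2^j\exp(-4M) \leq M^{-2}$. Hence
\[ |\mu_f|\Big((H')^\perp \setminus \bigcup_{l \leq j}H_l^\perp\Big) = \|\Pi P_{H'}f\|_A \geq \|\Pi P_{H'}f\|_\infty \geq 1 - 3M^{-2}, \]
which gives (iv).
\end{proof}

\section{Possible improvements}

The natural conjecture, raised in \cite{gs}, is that $L \leq \exp(CM)$. One may hope for this for every integer-valued $f$. We fall short of it in two ways.

The first is the factor $M^{C/\log\log M}$. The filter in Lemma \ref{strong} has about $2^{k2^k}$ terms, which restricts $k$ to size $O(\log\log M)$, while Lemma \ref{circuits} is only useful when $n/M$ is at least $M^{C/k}$. A more economical filter would reduce this loss. Powers of $\log M$ would still remain, from Lemma \ref{weak} and Proposition \ref{conc}. Removing them as well would give the sharp bound $\|1_A\|_A \geq c\log|A|$ in Corollary \ref{littlewood}.

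The second is the factor $K$ in Theorem \ref{mainthm-discrete}, which is harmless for idempotents. It enters through the bound for $q$ on $[-1,1]$ in Lemma \ref{weak}, and again through the degree of $p$ in Proposition \ref{round}. We do not know how to avoid it in either place.

\appendix

\section{Reduction of Theorem \ref{mainthm} to the discrete case}\label{appendix}

Let $G$ be locally compact and let $\mu$ be idempotent. Take any representation \eqref{decomp}, and let $\Gamma$ be the intersection of the subgroups occurring in it. Then $\Gamma$ is open and $\wh{\mu}$ is constant on its cosets. It follows that $\mu$ is supported on the compact group $\Gamma^\perp$, whose dual is the discrete group $\wh{G}/\Gamma$ (see \cite[\S 2.7]{rudin}). So $\wh{\mu}$ defines a function $f : \wh{G}/\Gamma \to \{0,1\}$ with $\|f\|_A = \|\mu\|$.

Apply Theorem \ref{mainthm-discrete} to $f$ with $K = 1$, and pull the resulting cosets back to $\wh{G}$. Their subgroups contain $\Gamma$, so they are open. This proves Theorem \ref{mainthm}. \qed

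\end{document}
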